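\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
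\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}

\title{Roughness of the confining string in three-dimensional $U(1)$ lattice gauge theory at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider compact $U(1)$ gauge theory with the isotropic Villain action on a three-dimensional torus carrying one unit of electric flux, and prove that at every sufficiently weak coupling the flux sheet delocalizes at least logarithmically. Equivalently, the untilted interface of the three-dimensional integer-valued Gaussian free field is rough at high temperature. Göpfert and Mack had shown that this model confines at every coupling. Our proof combines a polymer expansion in their weak-coupling regime with reflection positivity and a multiscale argument of Fröhlich--Spencer type.
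\end{abstract}

\section{Introduction and results}

\subsection{Confining strings and roughening}

In a confining gauge theory, electric flux is squeezed into a tube. In Euclidean space-time this tube sweeps out a two-dimensional sheet, whose free energy per unit area is the string tension. If the sheet is parallel to a lattice plane, it may either lock to the lattice or wander away from it.

At strong coupling the sheet is rigid. This regime is accessible to expansions of the kind introduced by Dobrushin for the Ising interface \cite{D72}; see \cite{B84} for gauge theories. Around 1980 it was predicted that the sheet becomes rough at weaker coupling, while the theory still confines \cite{IPZ80,HHH81,L81,MW81}, and that its squared width then grows like the logarithm of its size \cite{LMW81}. This prediction underlies the effective string description of confinement.

Rigorous results on roughness mostly concern models in which the surface is by definition the graph of an integer-valued function. For these, delocalization at high temperature goes back to Fröhlich and Spencer \cite{FS81}; see \cite{L22,BPR24} for later approaches. For surfaces inside a fluctuating bulk, Laslier and Lubetzky \cite{LL26} recently obtained the Gaussian free field limit of tilted Ising interfaces at low temperature, and Jiang and Lang \cite{JL26} showed that the Ising model has no roughening transition in dimensions $d\ge4$. Tilted interfaces fluctuate already at zero temperature, so the first of these results does not address the roughening of a flat sheet.

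\subsection{The Villain gauge theory and its flux sheet}

The $U(1)$ gauge theory on $(\Z/L\Z)^3$ with Villain action gives to a field $\vartheta$ of edge angles the weight $\prod_p\sum_{n\in\Z}\exp(-\frac\beta2(d\vartheta_p-2\pi n)^2)$, where $p$ runs over the plaquettes. Weak coupling means large $\beta$. Fourier expansion turns the partition function into a sum over integer electric fields without sources. On the dual lattice these are closed integer one-forms, and their periods are the electric fluxes through the torus.

For $s\in\{0,1\}$, the sector with periods $(0,0,s)$ thus consists of the functions
\[
h\colon(\Z/L\Z)^2\times\Z\to\Z,\qquad h(x,t+L)=h(x,t)+s,
\]
modulo additive constants. Its partition function is
\[
Z_s=\sum_h\exp\Big(-\frac1{2\beta}\sum_e(\nabla_eh)^2\Big),
\]
where $e$ runs over the edges of the torus. We write $\Pp$ for the probability measure with $s=1$. It describes one closed string, or equivalently one horizontal interface of the nearest-neighbour integer-valued Gaussian free field at temperature $\beta$.

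We define the height $H_x$ of the sheet above $x$ as the smallest minimizer of
\[
\Z\ni H\longmapsto\sum_{t=1}^H\big(h(x,t)-\tfrac12\big),
\]
with the usual convention for $H\le0$. This is the position of the step in the least-squares fit of $h(x,\cdot)$ by a staircase $\lceil(\cdot-H)/L\rceil$. The differences $H_x-H_y$ depend only on the electric field $\nabla h$.

Polyakov \cite{P77} explained confinement in this model by the screening of monopoles, and Göpfert and Mack \cite{GM82} proved that the string tension is positive for every $\beta$. The case of the Wilson action is the subject of the recent preprint \cite{T26}. The width of the string has been studied numerically \cite{CPV16} and semiclassically \cite{ABS24}. We are not aware of a proof that it diverges in the isotropic model at any coupling.

\subsection{Main result}

We show that the sheet is rough at every sufficiently weak coupling. Write $|n|_L=\dist(n,L\Z)$.

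\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there is $\beta_0$ such that for every $\beta\ge\beta_0$ there is $d_0$ with the following property. If $L$ is a power of $2$ and $x,y\in(\Z/L\Z)^2$ satisfy $\dist(x,y)\ge d_0$, then
\[
\Pp\Big(|H_x-H_y|_L^2\ge\delta^{-1}\ln\dist(x,y)\Big)\ge1-\delta .
\]
\end{theorem}

The law of $H_x-H_y$ is symmetric, so in particular
\[
\operatorname{Var}(H_x-H_y)\ge(\delta^{-1}-1)\ln\dist(x,y),
\]
uniformly in $L$. The coupling stays fixed while the distance tends to infinity. Together with \cite{GM82}, this gives a range of couplings in which the theory confines and its string is rough.

\begin{remark}
The theorem concerns closed strings. Periodicity in the horizontal directions is needed for a chessboard estimate, and we do not treat sheets bounded by a Wilson loop. We also do not prove a matching upper bound.
\end{remark}

\subsection{Main ideas of the proof}

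At weak coupling the sheet is a sine-Gordon kink whose thickness $\xi$ is exponentially large in $\beta$. Moving a piece of it by one lattice unit should cost almost nothing, so the sheet should behave like an integer-valued surface at very high temperature. To use this at arbitrarily large distances we need an exact representation.

We first smooth the field as in \cite{GM82}, and separate phase boundaries from massive fluctuations as in \cite{GJS76,B78}. The fluctuations are written as a finite-range average of white noise, in such a way that all polymer weights are nonnegative. The cells of the expansion are stacked in vertical columns, each with its own random offset. One can then translate a single column, together with its cells and its noise, without changing the reference measure.

Next we show that the sheet is regular above most columns, with a Peierls bound for the exceptions. As the sheet is expected to wander, this bound has to be formulated relative to its local height. We obtain it from a chessboard estimate and a stability bound for the kink.

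Above regular columns, the logarithm of the weight has very small second differences under column translations. This lets us write the law of the heights as a mixture of planar discrete Gaussian fields with small conductances and a sparse set of frozen edges. The first differences are neither small nor symmetric, so we need a delocalization theorem that allows arbitrary linear terms. Without frozen edges, variance bounds with this uniformity are due to Garban and Sepúlveda \cite{GS24}, and to Ott and Schweiger \cite{OS25} for non-Gaussian potentials. Height functions with independent percolation disorder are treated in \cite{DEG26}. Our frozen set is dependent, and we give a direct proof. It follows the scheme of \cite{FS81}, in which integer constraints are eliminated scale by scale with the help of spin waves, and it handles sparse defects by the island argument of Gács \cite{G01}.

\medskip

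Section~\ref{sec:tech} states the two technical results. The expansion is set up in Section~\ref{sec:poly}, and the Peierls bound is proved in Section~\ref{sec:sheet}. Section~\ref{sec:red} contains the reduction to two dimensions and Section~\ref{sec:multi} the multiscale argument. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:end}.

\section{Main technical results}\label{sec:tech}

\subsection{General notation}

Distances are taken in the $\ell^\infty$ norm, and $\Delta\ge0$ is the lattice Laplacian. Norms and scalar products are sums over one period, and $\nabla_3$ is the vertical difference. The letters $C$ and $\kappa$ denote large and small positive universal constants that may change from line to line. We write $f\lesssim g$ for $f\le\beta^Cg$. Throughout, $\beta$ is large, and $L$ is a power of $2$ that is large in terms of $\beta$.

Let $G(0)=0.2527\ldots$ be the diagonal value of $\Delta^{-1}$ on $\Z^3$. We set
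\[
z_0=e^{-2\pi^2\beta G(0)},\qquad \xi=(8\pi^2\beta z_0)^{-1/2},\qquad \ell=\xi^{0.9}.
\]
Every power of $\beta$ is negligible compared with every positive power of $\xi$. Let $R$ be the power of $2$ in $[\xi\beta^3,2\xi\beta^3)$, and $N=L/R$. We cut $(\Z/L\Z)^2$ into squares of side $R$, indexed by $b\in(\Z/N\Z)^2$. The \emph{column} $b$ is the set of sites above the square $b$.

A random set $\cF$ is \emph{$\varepsilon$-sparse} if $\Pp(S\subset\cF)\le\varepsilon^{|S|}$ for all $S$. If sets $Z$ are selected independently with probabilities $p_Z$, Markov's inequality gives, for $0<\varepsilon<1$,
\begin{equation}\label{eq:cover}
\Pp(\text{the selected sets cover }S)\le\varepsilon^{|S|}\exp\Big(\sum_{Z\cap S\ne\varnothing}p_Z\,\varepsilon^{-|Z|}\Big).
\end{equation}

\subsection{Mixtures of discrete Gaussian fields}

A random field $n\colon(\Z/N\Z)^2\to\Z$, defined modulo constants, is a \emph{$(\theta,\varepsilon)$-mixture} if, on an extension of the probability space, there is a $\sigma$-field $\cH$ with the following properties.
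\begin{enumerate}
\item There is an $\cH$-measurable $\varepsilon$-sparse set $\cF$ of sites such that the gradients of $n$ on the edges with both endpoints in $\cF$ are $\cH$-measurable. These edges are called \emph{frozen}.
\item There are $\cH$-measurable $g_e\in(0,\theta]$ and $a_e\in\R$ such that, given $\cH$, the law of $n$ on the integer fields with the prescribed frozen gradients is proportional to
\[
\exp\Big(-\frac12\sum_eg_e(\nabla_en-a_e)^2\Big).
\]
\end{enumerate}

\subsection{The two main statements}

\begin{theorem}\label{thm:planar}
For every $\delta>0$ there is $\varepsilon>0$ such that the following holds. If $\theta\le\varepsilon$, $n$ is a $(\theta,\varepsilon)$-mixture and $\dist(b,b')\ge1/\varepsilon$, then for all $t\ge1$ and all integers $L\ge1$,
\[
\Pp\big(|n_b-n_{b'}|_L\le t\big)\le\delta+Ct\Big(\sqrt{\theta/\ln\dist(b,b')}+1/L\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:reduction}
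Let $\theta,\varepsilon,\delta>0$ and let $\beta$ be large enough. On an extension of the probability space of $h$ there are a field $(\hat H_b)_{b\in(\Z/N\Z)^2}$ and a probability measure $\tilde\Pp$ with $\Pp\le2\tilde\Pp$ such that
\begin{enumerate}
\item under $\tilde\Pp$, the field $\hat H$ is a $(\theta,\varepsilon)$-mixture;
\item $\Pp(|H_x-\hat H_b|_L>2\xi^5)\le\delta$ whenever $x$ lies in the square $b$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:reduction} takes up Sections~\ref{sec:poly}--\ref{sec:red}. Section~\ref{sec:multi}, on Theorem~\ref{thm:planar}, can be read independently.

\section{Monopoles and polymers}\label{sec:poly}

\subsection{Smoothing}

Let $\Gamma$ be the convolution operator obtained by truncating the kernel of $\sum_{j=1}^3\ell^2(1+\ell^2\Delta)^{-j}$ on $\Z^3$ at distance $\xi$, and let $K=1-\Delta\Gamma$. The truncation error is $O(e^{-\kappa\xi^{0.1}})$ in $\ell^1$, and $K$ equals $K_0=(1+\ell^2\Delta)^{-3}$ up to an error of this size. In particular $\Gamma>0$ and $0<K\le1$.

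Let $\zeta$ be a centred Gaussian field on the torus with covariance $\beta\Gamma K^{-1}$, independent of $h$. Put
\[
Y=h+\zeta,\qquad \phi=KY.
\]
The noise $\phi-Kh$ has the finite-range covariance $\beta\Gamma K$. Since $\Delta+K\Gamma^{-1}=\Gamma^{-1}$, the joint weight of $(h,Y)$ is
\begin{equation}\label{eq:joint}
\exp\Big(-\frac1{2\beta}\ip{\nabla Y}{K\nabla Y}-\frac1{2\beta}\ip{h-\phi}{\Gamma^{-1}(h-\phi)}\Big).
\end{equation}
By Poisson summation in $h$, the field $Y$ has weight $e^{-S(Y)}$, where
\[
S(Y)=\frac1{2\beta}\ip{\nabla Y}{K\nabla Y}+V(\phi),\qquad e^{-V(\phi)}=\sum_qe^{-2\pi^2\beta\ip q{\Gamma q}+2\pi i\ip q\phi},
\]
and $q$ runs over the integer functions on the torus. The omitted constants are the same for $s=0$ and $s=1$.

The next lemma is a version of the Mayer expansion of \cite{GM82}. We prove it in Appendix~\ref{app:mayer}.

\begin{lemma}\label{lem:mayer}
There is $z\in[z_0,2z_0]$ such that
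\[
-V(\phi)=\mathrm{const}-2z\sum_x(1-\cos2\pi\phi_x)+\sum_xP_x(\phi)+\sum_TP_T(\phi),
\]
where $T$ runs over the connected sets of more than $\xi$ sites. The functions $P_x$ and $P_T$ are nonnegative, $1$-periodic in each variable, and covariant under the lattice symmetries. Moreover:
\begin{enumerate}
\item $P_x$ depends only on the sites within distance $\xi$ of $x$, and $P_x(0)=0$. There is a kernel $\rho$ with $\|\rho\|_1\le\xi^{-2.18}$ such that $\sum_{y'}|\partial_y\partial_{y'}P_x|\le\rho(x-y)$.
\item $P_T$ depends only on the sites of $T$, and $\sum_{T\ni x}\exp(\xi^{-0.96}|T|)\|P_T\|_\infty\le1$.
\end{enumerate}
\end{lemma}

By Taylor's formula and periodicity,
\begin{equation}\label{eq:Px}
P_x(\phi)\le\sum_y\rho(x-y)\dist(\phi_y,\Z)^2 .
\end{equation}

Let $Q=\beta^{-1}\Delta K+8\pi^2zK^2$. We need a finite-range approximation of $Q^{-1/2}$. If $K$ is replaced by $K_0$, the symbol of $Q^{-1/2}$ is
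\[
\sqrt\beta\,(1+\ell^2\hat\Delta)^3\big(\hat\Delta(1+\ell^2\hat\Delta)^3+8\pi^2\beta z\big)^{-1/2}.
\]
An imaginary momentum of size $\kappa/\xi$ changes the last bracket by at most half its value. The kernel is therefore bounded by $\xi^Ce^{-\kappa|x|/\xi}$. Let $A$ be its truncation at distance $\xi\beta^2$, multiplied by $1-\xi^{-100}$.

The operator $M=1-A^2Q$ has range $C\xi\beta^2$. Its diagonal entries are $(2+o(1))\xi^{-100}$, and its off-diagonal row sums are $O(e^{-\kappa\beta^2})$. Hence $A$ is invertible, and diagonal dominance gives
\[
\tfrac12\ip\omega{M\omega}=\sum_xe_x(\omega),\qquad 0\le e_x(\omega)\le\sum_y|M_{xy}|(\omega_x^2+\omega_y^2),
\]
for translation-covariant quadratic forms $e_x$ of the same range. We have $K^2A^2\lesssim K_0(\Delta+\xi^{-2})^{-1}$ and $A^2\lesssim\ell^6$. Plancherel's formula then yields, for $j=0,1,2$,
\begin{equation}\label{eq:kernels}
\|KA\|_{2\to2}\lesssim\xi,\quad \|\nabla_3^jKA\delta_0\|_2\lesssim\xi^{-0.45}\ell^{-j},\quad \|K^2A^2\delta_0\|_2\lesssim\xi^{1/2},\quad \|A\delta_0\|_1\le\xi^5 .
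\end{equation}
The ranges of all these operators are much smaller than $R$.

\subsection{Labels and white noise}

Give each column $b$ an independent uniform \emph{offset} $o_b\in\Z/R\Z$, and cut it at the heights $o_b+R\Z$ into cubes of side $R$, called \emph{cells}. The distance between two cells is the distance between their centres divided by $R$. Cells are \emph{adjacent} if their distance is at most $1$, and \emph{linked} if it is at most $30$. Connectedness of sets of cells refers to links. We write $c^+$ for the set of sites within distance $3R$ of the centre of $c$, and $\bar\phi_c$ for the mean of $\phi$ over $c$.

Define
\[
W(t)=\xi(|t|-\tfrac12)_+^2+\ln\sum_{n\in\Z}e^{-\xi(|t-n|-1/2)_+^2}.
\]
Then $\xi(|t|-\frac12)_+^2\le W(t)\le\xi t^2+2$, we have $W\le\xi^{-1}$ on $[-\frac14,\frac14]$, and $W'$ is $C\xi$-Lipschitz. Given $\phi$ and the offsets, we sample \emph{labels} $\sigma_c\in\Z$ independently over one period, with probabilities $e^{-W(\bar\phi_c-\sigma_c)}$. We extend them with the same periods as $h$, and also view $\sigma$ as a function on sites.

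A \emph{jump cell} is a cell whose label differs from that of an adjacent cell. Let $J$ be the set of cells within distance $50$ of a jump cell. Let $\|d\sigma\|^2$ be the sum of $(\sigma_c-\sigma_{c'})^2$ over adjacent pairs.

Fix a symmetric probability kernel $B$ of range $\xi$ whose differences of order $j\le4$ are $O(\xi^{-3-j})$. Define $k$, $\omega$ and $\chi$ by
\[
k=B\sigma,\qquad Y=k+A\omega,\qquad \chi=KA\omega,
\]
so that $\phi=Kk+\chi$. Given the offsets, the weight of $(\sigma,\omega)$ is
\begin{equation}\label{eq:weight}
\exp\Big(-\tfrac12\|\omega\|_2^2+\sum_cU_c+\sum_TP_T(\phi)\Big),
\end{equation}
up to a constant that depends neither on $s$ nor on the offsets. Here
\begin{multline}\label{eq:U}
U_c=\sum_{x\in c}\Big[4\pi^2z\chi_x^2-2z(1-\cos2\pi\phi_x)-\frac1\beta\chi_x(\Delta k)_x-\frac1{2\beta}(\nabla k\cdot K\nabla k)_x\Big]\\
+\sum_{x\in c}\big[P_x(\phi)+e_x(\omega)\big]-W(\bar\phi_c-\sigma_c)+\xi^{-1}.
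\end{multline}
Let $\osc_c\sigma$ be the oscillation of $\sigma$ over the sites within distance $R/2$ of $c$. We call $c$ \emph{flat} if $\osc_c\sigma=0$.

\begin{lemma}\label{lem:U}
We have $U_c\ge-\beta^C\xi(\osc_c\sigma)^2$. If $c$ is flat, and $|\chi|\le10\xi^{-0.43}$ and $|\omega|\le\xi^{10}$ within distance $R/2$ of $c$, then $U_c\le\xi^{-0.03}$.
\end{lemma}

\begin{proof}
Let $g(t)=t^2/2-1+\cos t$, which is convex and nonnegative. If $c$ is flat, the first line of \eqref{eq:U} equals $2z\sum_{x\in c}g(2\pi\chi_x)\ge2zR^3g(2\pi\bar\chi_c)$. Since $zR^3\ge\kappa\beta^8\xi$, this exceeds $W(\bar\chi_c)$ when $|\bar\chi_c|\ge\frac14$. Hence $U_c\ge0$. The upper bound follows from $g(t)\le t^4$ and \eqref{eq:Px}, which give $U_c\lesssim\xi^{-0.04}$.

If $c$ is not flat, we have $|Kk-\sigma_c|+\xi|\nabla k|+\xi^2|\Delta k|\le C\osc_c\sigma$ near $c$. Half of the term $4\pi^2z\sum\chi_x^2$ absorbs the contribution $2\xi\bar\chi_c^2$ from $W$, and the other half absorbs the term linear in $\chi$. What remains is at least $-\beta^C\xi(\osc_c\sigma)^2$.
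\end{proof}

\subsection{A polymer expansion with nonnegative weights}

We expand $e^{U_c}=1+(e^{U_c}-1)$ for $c\notin J$, and $e^{P_T}=1+(e^{P_T}-1)$ for all $T$. Equivalently, we declare these cells and sets \emph{active}, independently given the fields, with probabilities $1-e^{-U_c}$ and $1-e^{-P_T}$.

A \emph{configuration} consists of the labels, modulo constants, and the active objects. Its \emph{support} consists of $J$, the active cells, and the cells that meet an active $T$. Its weight is $\E_\omega\,\mathsf w(\omega)$, where $\E_\omega$ is the expectation over standard white noise and
\[
\mathsf w(\omega)=\prod_{c\in J}e^{U_c}\prod_{c\text{ active}}(e^{U_c}-1)\prod_{T\text{ active}}(e^{P_T}-1)\ge0 .
\]
From now on $Z_s$ is normalized as the sum of these weights. It does not depend on the offsets.

A \emph{polymer} $\gamma$ is the part of a configuration carried by one connected component of its support, and $|\gamma|$ is its number of cells. The restriction of $\nabla\sigma$ to $\gamma$ is a closed form. It is therefore the gradient of a label field $\sigma^\gamma$ on $\Z^3$, with some periods in $\Z^3$. We call $\gamma$ \emph{trivial} if these periods vanish. If $|\gamma|<\kappa N$, then $\gamma$ is trivial, and we normalize $\sigma^\gamma$ to vanish beyond distance $C|\gamma|$ from $\gamma$. For larger trivial polymers we let $\sigma^\gamma$ vanish on some cell.

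Different polymers depend on disjoint sets of variables $\omega_x$. Hence $Z_s$ is the sum of $\prod_\gamma w(\gamma)$ over the families of mutually unlinked polymers with total periods $(0,0,s)$, where $w(\gamma)$ is the weight of $\gamma$ alone.

For $\phi$ and $\sigma$ with the same periods, define
\begin{gather*}
\cE(\phi,\sigma)=\frac1{2\beta}\|\nabla\phi\|_2^2+2z\sum_x(1-\cos2\pi\phi_x)+\xi\sum_c(|\bar\phi_c-\sigma_c|-0.6)_+^2,\\
D_c=\max_{\dist(c,c')\le2}\ \sum_{x\in c^+}(\phi_x-\sigma_{c'})^2 .
\end{gather*}
The energy of a kink per unit area is $\tau=\frac2\pi\sqrt{8z/\beta}$, and $\tau L^2\lesssim\xi N^2$. The following lemma is proved in Appendix~\ref{app:kink}.

\begin{lemma}\label{lem:kink}
\begin{enumerate}
\item For arbitrary periods, $\sum_cD_c\lesssim\xi^2\cE(\phi,\sigma)$.
\item For periods $(0,0,1)$, one can omit $9$ consecutive cells in each column so that the sum of $D_c$ over the remaining cells is $\lesssim\xi^2\big(\cE(\phi,\sigma)-(1-C/\xi)\tau L^2\big)$.
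\item $Z_1/Z_0\ge\exp(-\tau L^2-\xi^{0.9}N^2)$.
\end{enumerate}
\end{lemma}

To a configuration with $n$ active cells we associate the majorant
\[
\mathsf m=e^{-\xi^{0.9}\|d\sigma\|^2}\,\xi^{-0.02n}\prod_{T\text{ active}}2\|P_T\|_\infty .
\]

\begin{lemma}\label{lem:weights}
Fix a configuration with arbitrary periods and a set $\cS$ of cells that are not active. There is a field $\phi'$, depending on $\omega$, such that $|\phi-\phi'|\le\xi^{-0.44}$ on $\cS$ and
\[
\E_\omega\Big[\mathsf w(\omega)\prod_{c\in\cS\setminus J}e^{U_c}\ \exp\big((1-\xi^{-0.02})\cE(\phi',\sigma)\big)\Big]\le e^{2|\cS|}\,\mathsf m .
\]
\end{lemma}

\begin{proof}
Let $\cX$ be the union of $J$, $\cS$ and the active cells. Let $\cT$ be the set of $\omega$ such that $|\omega|\le\xi$ and $|KA\omega|\le\xi^{-0.44}$ within distance $R$ of $\cX$. The Gaussian measure of an intersection of symmetric slabs is at least the product of their measures \cite{S67}. So \eqref{eq:kernels} gives $\Pp_\omega(\cT)\ge\exp(-\xi^{-10}|\cX|)$.

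Let $\omega-u$ be the point of $\cT$ nearest to $\omega$. Following Maurey \cite{M91}, apply the Prékopa--Leindler inequality, with weights $1-\xi^{-1}$ and $\xi^{-1}$, to the functions $\one_\cT e^{-\|\omega\|_2^2/2}$ and $e^{(1-\xi^{-1})\|u\|_2^2/2-\|\omega\|_2^2/2}$. It gives
\begin{equation}\label{eq:maurey}
\E_\omega\exp\big(\tfrac12(1-\xi^{-1})\|u\|_2^2\big)\le\Pp_\omega(\cT)^{-\xi}\le e^{|\cX|}.
\end{equation}

Put $Y'=k+Au$, $\chi'=KAu$ and $\phi'=KY'$. Let $\cE'\ge\cE(\phi',\sigma)$ be obtained by replacing $\|\nabla\phi'\|_2^2$ with $\ip{\nabla Y'}{K\nabla Y'}$. Lemma~\ref{lem:kink}(1) gives $\xi\|d\sigma\|^2+\xi^{-2}\|\chi'\|_2^2\lesssim\cE'$. Also $\|\nabla k\|_2^2\lesssim\xi\|d\sigma\|^2$ and $\|u\|_2^2\le2\ip{Au}{QAu}$. Consequently
\begin{equation}\label{eq:coercive}
\|u\|_2^2+\xi^{-2}\|\chi'\|_2^2+\xi\|d\sigma\|^2\lesssim\cE'.
\end{equation}

Let $U'_c$ be the first line of \eqref{eq:U} evaluated at $(\chi',\phi')$, minus $\xi(|\bar\phi'_c-\sigma_c|-0.6)_+^2$. As in Lemma~\ref{lem:U}, $U'_c\ge0$ for flat cells. Thus
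\[
\sum_{c\in\cX}U'_c\le\sum_{\text{all }c}U'_c=\tfrac12\ip{Au}{QAu}-\cE'\le\tfrac12\|u\|_2^2-\cE'.
\]
We compare $U_c$ with $U'_c$. The label term in $U_c$ is at most the one in $U'_c$. On flat cells we use \eqref{eq:Px} and $g(s+t)-g(s)\le2|t|s^2+2|t|^3$, and get
\[
U_c-U'_c\lesssim\xi^{-0.06}+\sum_{x\in c^+}\big(\xi^{-2.18}\chi_x'^2+\xi^{-100}u_x^2\big).
\]
On the other cells the same bound holds with the additional term $\xi^{0.82}(\osc_c\sigma)^2$. By \eqref{eq:coercive},
\begin{equation}\label{eq:sumU}
\sum_{c\in\cX}U_c\le\tfrac12\|u\|_2^2-(1-\xi^{-0.17})\cE'+|\cX|.
\end{equation}

For an active cell, $e^{U_c}-1\le e^{U_c}\min(1,U_c)$. If $\sum_{c^+}u_x^2\le\xi^{0.035}$, then \eqref{eq:kernels} and Lemma~\ref{lem:U} give $U_c\le\xi^{-0.03}$. So in all cases
\[
\min(1,U_c)\le\xi^{-0.03}\exp\Big(\xi^{-0.03}\sum_{x\in c^+}u_x^2\Big).
\]
Finally, \eqref{eq:coercive} and $|J|\le C\|d\sigma\|^2$ imply
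\[
(\xi^{-0.02}-\xi^{-0.17})\cE'\ge C\xi^{-0.03}\|u\|_2^2+\xi^{0.9}\|d\sigma\|^2+2|J|.
\]
The lemma follows from these two bounds, \eqref{eq:sumU} and \eqref{eq:maurey}.
\end{proof}

In particular $w(\gamma)\le\mathsf m(\gamma)$. A set $T$ meets at most $C|T|/\xi$ cells, and a given cell belongs to at most $C^n$ connected sets of $n$ cells. Therefore
\begin{equation}\label{eq:KP}
\sum_{\gamma\ni c}\mathsf m(\gamma)\,e^{\|d\sigma^\gamma\|^2}\xi^{\kappa|\gamma|}\le1 .
\end{equation}
For a set $\cD$ of cells, let $\Xi(\cD)$ be the partition function of the trivial polymers not linked to $\cD$. By \eqref{eq:KP} and the Kotecký--Preiss theorem \cite{KP86},
\begin{equation}\label{eq:cluster}
\ln\frac{\Xi(\cD)}{\Xi(\varnothing)}=-\sum_{\cX\text{ linked to }\cD}\Phi(\cX),\qquad \sum_{\cX\ni c}|\Phi(\cX)|\,\xi^{\kappa|\cX|}\le1 .
\end{equation}
Here $\cX$ is a connected set of cells, and $\Phi(\cX)$ depends only on the polymers inside $\cX$. Nontrivial polymers have at least $\kappa N$ cells, so their majorants sum to at most $N^3\xi^{-\kappa N}$. Hence, for all offsets,
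\begin{equation}\label{eq:Xi}
Z_0/2\le\Xi(\varnothing)\le Z_0 .
\end{equation}

We call the family of nontrivial polymers the \emph{sheet}. Its label field is $\sigma^*=\sigma-\sum_{\gamma\text{ trivial}}\sigma^\gamma$.

\section{Local control of the sheet}\label{sec:sheet}

From now on $s=1$.

\subsection{Defects at prescribed positions}

Let $S_{\rm loc}$ be $S$ without the terms $P_T$, and let $\eta=A\,\partial S_{\rm loc}/\partial Y$. This field is a finite-range function of $\phi$. A cell $c$ is \emph{large} if $D_c>\xi^{2.99}$; every jump cell is large. It is \emph{noisy} if
\[
|\nabla_3^jKA(\one_b\eta)(x)|>\xi^{-0.43}\ell^{-j}
\]
for some $x\in c^+$, some column $b$ and some $j\in\{0,1,2\}$. For a set $\cS$ of cells, let $\exc(\cS)$ be the least number of cells that must be deleted so that, in each column, the rest fits into $9$ consecutive cells.

\begin{lemma}\label{lem:fixed}
Conditionally on the offsets, for every set $\cS$ of cells and all integers $p_c\ge1$,
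\begin{align}
\Pp(\text{all }c\in\cS\text{ are large})&\le\exp\big(\xi^{0.981}N^2-\xi^{0.988}\exc(\cS)\big),\label{eq:large}\\
\Pp(D_c\ge\xi^{3.1}p_c\text{ for all }c\in\cS)&\le\exp\Big(\xi^{1.01}N^2-\xi^{1.09}\sum_{c\in\cS}p_c\Big),\label{eq:huge}\\
\Pp(\text{all }c\in\cS\text{ are noisy})&\le\exp(-\xi^{0.03}|\cS|).\label{eq:noisy}
\end{align}
\end{lemma}

\begin{proof}
Consider the event that $D_c\ge d_c$ for all $c\in\cS$, where $d_c\ge\xi^{2.99}$. Let $\cS'$ be the set of cells within distance $4$ of $\cS$. Perform the polymer expansion without expanding the cells of $\cS'$. The trivial polymers not linked to $\cS'$ contribute a factor of at most $Z_0$. To the other polymers we apply Lemma~\ref{lem:weights}. By \eqref{eq:KP}, the majorants of such families sum to at most $e^{C|\cS|+1}$.

On our event, $D_c(\phi',\sigma)\ge d_c/2$ for $c\in\cS$. Its probability is therefore at most
\[
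\frac{Z_0}{Z_1}\,e^{C|\cS|+1}\exp\Big(-(1-\xi^{-0.02})\inf\{\cE:\ D_c\ge d_c/2\text{ on }\cS\}\Big),
\]
where the infimum is over fields with periods $(0,0,1)$. Since $|\cS|\le9N^2+\exc(\cS)$, Lemma~\ref{lem:kink} gives \eqref{eq:large} and \eqref{eq:huge}.

The Hessian of $S_{\rm loc}$ is at most $2Q$, and $\E\,e^{S(Y)-S(Y-Af)}=1$ for every $f$. If $f$ is supported within distance $4R$ of $\cS$, it follows that $\E\,e^{\ip\eta f}\le\exp(\|f\|_2^2+|\cS|)$, where $|\cS|$ accounts for the terms $P_T$. By \eqref{eq:kernels}, a noisy cell has $\ip\eta{f_c}\ge\xi^{0.019}$ for one of at most $\xi^4$ unit vectors $f_c$ supported near $c$. These vectors satisfy $\|\sum_cf_c\|_2^2\le C|\cS|$. Chernoff's bound and a union bound give \eqref{eq:noisy}.
\end{proof}

\subsection{Defects relative to the local height}

Number the cells of a column of $(\Z/L\Z)^2\times\Z$ upwards. The \emph{anchor} of the column is the lowest cell $i$ at which the partial sums of $\one_{\{\sigma_j\ge1\}}-\frac12$ are minimal. It is a jump cell, and for every $t\ge1$,
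\begin{equation}\label{eq:anchor}
\begin{gathered}
\text{at least half of }\sigma_{i-t+1},\dots,\sigma_i\text{ are }\le0,\\
\text{at least half of }\sigma_{i+1},\dots,\sigma_{i+t}\text{ are }\ge1 .
\end{gathered}
\end{equation}
As a cell of the torus, the anchor does not depend on the additive constant in $\sigma$. The \emph{core} of a column consists of its cells within distance $10$ of the anchor. Put
\[
X_c=\one\{c\text{ is large and not in the core}\}+\one\{c\text{ is noisy}\}+\lfloor\xi^{-3.1}D_c\rfloor .
\]
For $i\in\Z/N\Z$, let $X_{b,i}$ be the value of $X$ at the $i$-th cell above the anchor of $b$.

An anchor need not lie on the sheet, because a tall column contains many bubbles of the bulk. We control the entropy of the anchors by the following construction. A \emph{contour} is a connected component of the set of jump cells. Like a polymer, a contour has its own label field, and is trivial or nontrivial.

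Start with the union of the nontrivial contours, which meets every column. As long as some anchor is not in the current set, let $t$ be its distance to that set within its column. Add the \emph{segment} formed by the $2t-1$ cells of the column at distance less than $t$ from the anchor, together with all contours that meet this segment. The final set $\cK$ is the \emph{skeleton}. It contains all anchors, and each of its components contains a nontrivial contour.

\begin{claim}\label{cl:segment}
The contours added with a segment are trivial and were not added before. Their total size is at least $\kappa$ times the length of the segment.
\end{claim}

\begin{proof}
The current set contains every contour that it meets, which gives the first assertion. The second is clear if $t=1$, or if one of the contours has at least $\kappa N$ cells. Otherwise, on the segment, $\sigma$ is a constant plus the sum of the label fields of these contours. By \eqref{eq:anchor}, at least $(t-1)/2$ labels differ from this constant. A contour $\gamma$ accounts for at most $C|\gamma|$ of them.
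\end{proof}

\begin{lemma}\label{lem:anchored}
For all integers $p_{b,i}\ge0$,
\[
\Pp(X_{b,i}\ge p_{b,i}\text{ for all }b,i)\le\exp\Big(-\xi^{0.02}\sum_{b,i}p_{b,i}\Big).
\]
\end{lemma}

\begin{proof}
Keep only the columns in a coset of $(16\Z/N\Z)^2$ that carries at least $1/256$ of $\sum p_{b,i}$. Tile the horizontal torus by squares of side $16R$ centred at these columns. The variables $X_{b,\cdot}$ depend only on $\nabla h$, on the noise $K\zeta$ and on the other auxiliary variables within horizontal distance $4R$ of the centre of $b$. Given $h$, the events in different tiles are therefore independent. Their conditional probabilities $f_b$ are reflection-symmetric functions of $\nabla h$ in the tiles.

The law of $h$ is reflection positive across the vertical planes between tiles. Indeed, $e^{-(m-n)^2/2\beta}$ is a positive definite kernel, and the period affects only vertical edges. The additive constant is handled by adding a mass on one period and letting it tend to zero. The chessboard estimate \cite{FILS78} then states that $\E\prod_bf_b\le\prod_b\mathfrak z(f_b)$, where $\mathfrak z(f)^{N^2/256}$ is the expectation of the product of the copies of $f$ in all tiles.

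It thus suffices to consider one pattern $(p_i)$ with $p=\sum_ip_i\ge1$, imposed in all the columns of the coset, and to bound its probability by $\exp(-\kappa\xi^{0.03}pN^2)$. Fix the offsets. There are at most $C^n$ sets of $n$ cells whose components all have at least $\kappa N$ cells. By Claim~\ref{cl:segment}, a proportion $\kappa$ of $\cK$ consists of jump cells. So \eqref{eq:large} gives, for a large constant $C_1$,
\[
\Pp(|\cK|>C_1pN^2)\le\exp(-\xi^{0.9}pN^2).
\]
On the complementary event there are at most $C^{pN^2}$ possibilities for the anchors.

Fix the anchors. At the cost of another factor $C^{pN^2}$, fix also how each required value $p_i$ is divided between the three summands of $X$. One of the three summands receives a total of at least $\kappa pN^2$. If it is the second or third, we use \eqref{eq:noisy} or \eqref{eq:huge}. If it is the first, we apply \eqref{eq:large} to the cells concerned together with all the anchors. A column with $j\ge1$ such cells outside its core contributes at least $\max(1,j-8)\ge j/9$ to $\exc$. In each case we obtain the required bound.
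\end{proof}

A cell $c$ is \emph{tainted} if $X_{c'}\ge\max(1,\dist(c,c')^3)$ for some cell $c'$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item If $c$ is neither large nor noisy, then $\sigma$ is constant within distance $R$ of $c$, and $|\chi|\le10\xi^{-0.43}$ within distance $R/2$ of $c$.
\item If $c$ is not tainted, then $|\omega|\le\xi^{10}$ and $|\sigma-\sigma_c|\le C\xi^{0.05}$ within distance $R$ of $c$. Within distance $R/2$ of $c$, for every column $b$ and $j\le2$,
\[
|\nabla_3^jKA(\one_b\omega)|\lesssim\xi^{0.1}\ell^{-j}.
\]
\end{enumerate}
In particular, $0\le U_c\le\xi^{-0.03}$ for every untainted cell outside the cores.
\end{lemma}

\begin{proof}
Since $(1-M)\omega=AQ(Y-k)$, we have
\begin{equation}\label{eq:eom}
(1-M)\omega=A(\beta^{-1}\Delta+8\pi^2zK)\chi=\eta+KAf,
\end{equation}
where
\[
f_y=8\pi^2z\chi_y-4\pi z\sin2\pi\phi_y+\sum_x\partial_yP_x(\phi)-\beta^{-1}(\Delta k)_y .
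\]

(1) The labels within cell distance $2$ of $c$ agree, since otherwise $D_c\ge R^3$. So $\phi=\sigma_c+\chi$ within distance $0.9R$ of $c$, and there $\sum\chi^2\le\xi^{2.99}$. Applying $KA$ to \eqref{eq:eom} gives
\[
\chi=M\chi+KA\eta+K^2A^2f .
\]
The first two terms are together at most $5\xi^{-0.43}$, because at most four columns contribute to $KA\eta$ at a given site. Using $|f|\lesssim\xi^{-2}|\chi|+\xi^{-2.18}$ and \eqref{eq:kernels}, we first obtain $|\chi|\lesssim\xi^{-0.005}$.

Now suppose that $|\chi|\le a\lesssim\xi^{-0.005}$ on some neighbourhood of $c$. After shrinking the neighbourhood by $C\xi\beta^2$ we have $|f|\lesssim\xi^{-2}a^3+\xi^{-2.18}a$, and hence $|\chi|\le5\xi^{-0.43}+\xi^{-0.009}a$. Fifty iterations prove the assertion.

(2) As $X_c=0$, we have $D_c\le\xi^{3.1}$, which bounds the labels. On a cell at distance $d$ from $c$ we have $|\chi|\le\xi^2(1+d^3)$. The first identity in \eqref{eq:eom} and the Neumann series for $(1-M)^{-1}$ give the bound on $\omega$.

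Within distance $0.9R$ of $c$, the $\ell^2$ norm of $f$ is $\lesssim\xi^{-0.45}$. So that of $KAf$ is $\lesssim\xi^{0.55}$ within distance $0.8R$. Apply $\nabla_3^jKA\one_b$ to $\omega=M\omega+\eta+KAf$, and use \eqref{eq:kernels} and the fact that $c$ is not noisy.

The last assertion follows from Lemma~\ref{lem:U}.
\end{proof}

\subsection{A Peierls bound for columns}

\begin{lemma}\label{lem:peierls}
There are integer random variables $t_b\ge0$ such that, for all integers $p_b\ge0$,
\begin{equation}\label{eq:peierls}
\Pp(t_b\ge p_b\text{ for all }b)\le\xi^{-\kappa\sum_bp_b}.
\end{equation}
The support of the sheet has at most $C+t_b$ cells in column $b$. If $t_b=0$, in which case we call $b$ \emph{clean}, then:
\begin{enumerate}
\item the jump cells of the sheet in $b$ lie in the core and include the anchor;
\item the cells of the support of the sheet in $b$ are neither tainted nor active, and meet no active set $T$;
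\item the anchors of the adjacent columns are within distance $22$ of the anchor of $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a cell \emph{unlucky} if it is active and untainted, or if it meets an active $T$. Active cells lie outside $J$, hence outside the cores. By Lemma~\ref{lem:regular} and \eqref{eq:cover}, the unlucky cells form a $\xi^{-\kappa}$-sparse set conditionally on the fields, labels and offsets. Let $X'_c=X_c+\one\{c\text{ is unlucky}\}$.

Consider the union of $\cK$, $J$, the tainted cells and the unlucky cells. Let $\cG$ be the union of its components that meet $\cK$. It contains the support of the sheet. A \emph{defect} is a cell $c\in\cG$ with $X'_c\ge1$. A column is \emph{dirty} if it is within horizontal distance $1000(X'_c)^{1/3}$ of some defect $c$. It is \emph{calm} if it is not within horizontal distance $500(X'_c)^{1/3}$ of any defect $c$. Let $t_b$ be the number of cells of $\cG$ in $b$ if $b$ is dirty, and $0$ otherwise.

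\emph{Step 1: columns without defects.} In such a column all jump cells of $\cG$ lie in the core. They therefore belong to a single contour and to a single polymer. Both are nontrivial, because $\cG$ contains all nontrivial contours and the sheet, and these have jump cells in every column. The total vertical period of the contours in $\cG$ is $1$, so the label increases by $1$ across the core.

The cells just above and just below the core are not jump cells. Each adjacent column thus has a jump cell within distance $12$ of the anchor. If that column has no defect either, the two anchors are within distance $22$.

It follows that every column met by a trivial contour of $\cK$ contains a defect. A calm column therefore contains no segment. It also contains no tainted or unlucky cell of $\cG$. So all its cells in $\cG$ are within distance $50$ of a jump cell in a nearby core, and hence within distance $2000$ of its own anchor. This proves all assertions except \eqref{eq:peierls}.

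\emph{Step 2: the cost of a dirty region.} Let $S$ be a nearest-neighbour component of the set of dirty columns, and let $\cA$ be the part of $\cG$ above $S$. We claim that
\begin{equation}\label{eq:cost}
|\cA|\le C\sum_{c\in\cA}X'_c .
\end{equation}
The right-hand side bounds $|S|$ and the numbers of tainted and unlucky cells in $\cA$. Every jump cell of $\cG$ is a defect or lies in a core, so it also bounds $|J\cap\cA|$. By Step 1, a trivial contour of $\cK$ that meets a column of $S$ lies entirely above $S$. Claim~\ref{cl:segment} therefore bounds the total length of the segments in $\cA$ by $C|J\cap\cA|$. This proves \eqref{eq:cost}.

\emph{Step 3: the entropy of a dirty region.} Split $\cA$ into components, now allowing steps of length $10^4$. We claim that all but at most one of them have at least $\kappa N$ cells.

The part of $\nabla\sigma$ carried by one component is closed above $S$. Its vertical period is therefore the same in all columns of $S$. A calm column of $S$ meets only one component, whose vertical period must be $1$. That component then meets every column of $S$, so it is the only one that meets calm columns. All columns of $S$ within distance $30$ of the complement of $S$ are calm. Any other component is thus a union of components of $\cG$, and contains a nontrivial contour. This proves the claim.

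Index a cell by its column and the integer part of its height divided by $R$. Given one column of $S$ and given $|\cA|=n$, the claim leaves at most $C^n$ possibilities for $\cA$ up to vertical translation. The anchors of $S$ belong to $\cA$. After choosing them, in at most $2^n$ ways, we know the coordinates $(b,i)$ of all cells of $\cA$ relative to the anchors.

\emph{Step 4: the union bound.} Suppose that $t_b\ge p_b$ for all $b$, and that $p\ne0$. The sets $\cA$ above the dirty components that meet the support of $p$ have total size $n\ge\sum_bp_b$. By Step 3 there are at most $C^n$ possibilities for their coordinates relative to the anchors. By \eqref{eq:cost}, with another factor $C^n$ we can prescribe lower bounds for the $X_{b,i}$, and a set of unlucky cells, with total at least $\kappa n$. By Lemma~\ref{lem:anchored} and the conditional sparseness of the unlucky cells, each prescription has probability at most $\xi^{-\kappa n}$. Summing over $n$ gives \eqref{eq:peierls}.
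\end{proof}

\section{Reduction to two dimensions}\label{sec:red}

We now prove Theorem~\ref{thm:reduction}. Let $\hat H_b+1$ be the lowest height in column $b$ at which $\sigma^*\ge1$. Adding a constant to $\sigma^*$ shifts all the $\hat H_b$ by the same multiple of $L$.

\subsection{Translating columns}

Define $\tilde\Pp$ by $d\tilde\Pp/d\Pp\propto1/\Xi(\varnothing)$, which is a function of the offsets. By \eqref{eq:Xi}, this density lies between $\frac12$ and $2$. Let $\cD$ be the support of the sheet. We keep $\omega$ within distance $R/2$ of $\cD$, and replace it elsewhere by independent white noise. The \emph{state} consists of the offsets, the sheet and this field $\omega$. In this subsection and the next, $J$ and $U_c$ are computed from $\sigma^*$.

Under $\tilde\Pp$, the density of the state with respect to counting measure and white noise is proportional to $\mathsf w(\omega)\,\Xi(\cD)/\Xi(\varnothing)$. Divide each term $-\Phi(\cX)$ in \eqref{eq:cluster} equally among the cells of $\cD$ linked to $\cX$. Then collect the shares according to the column $b$ of the cell and the set $Z$ of columns met by $\cX$. If $s_b$ is the number of cells of $\cD$ in $b$, the resulting term is at most $s_b\xi^{-\kappa|Z|}$ in absolute value. After adding this bound to it, we obtain the density
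\begin{equation}\label{eq:density}
\prod_be^{F_b}\prod_{b,Z}e^{\Psi_{b,Z}}\prod_{c\text{ active}}(e^{U_c}-1)\prod_{T\text{ active}}(e^{P_T}-1),
\end{equation}
where
\[
0\le\Psi_{b,Z}\le2s_b\xi^{-\kappa|Z|},\qquad F_b=\sum_{c\in J,\ c\subset b}U_c-s_b\sum_Z\xi^{-\kappa|Z|}.
\]
Here $Z$ is connected by steps of length $30$ and comes within distance $30$ of $b$, so the last sum is at most $C\xi^{-\kappa}$. The term $\Psi_{b,Z}$ depends only on the columns within distance $100$ of $Z$, and $F_b$ only on those within distance $60$ of $b$. Each is invariant under a common vertical translation of these columns.

A column is \emph{simple} if it meets no active object of the sheet, and all vertical jumps of $\sigma^*$ in it occur within $21$ consecutive cells. Clean columns are simple. Let $\cF_0$ be the set of columns within distance $200$ of a column that is not simple. Let $n\colon(\Z/N\Z)^2\to\Z$ be constant on each nearest-neighbour component of $\cF_0$. It acts on the state by translating the offset, labels, active objects and noise of each column $b$ vertically by $n_b$. This sends $\hat H$ to $\hat H+n$.

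\begin{claim}\label{cl:action}
The result is again a state, with the same set $\cF_0$.
\end{claim}

\begin{proof}
Simplicity of a column is preserved. The neighbourhood of an active object moves rigidly, so active cells stay outside $J$. It remains to check that every polymer of the new configuration is nontrivial.

Suppose that the polymer has a jump cell in a column which is simple and has only simple adjacent columns. If the jump is between two columns, follow it upwards until the label changes in one of them. We find that the polymer contains a vertical jump of a simple column, hence all vertical jumps of that column. Its vertical period is then $1$.

Otherwise, all jump cells and active objects of the polymer are within distance $1$ of columns that are not simple. Its $100$-neighbourhood then lies above one component of $\cF_0$. So it is a translate of a polymer of the original sheet.
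\end{proof}

The action preserves the reference measure. Conditionally on the orbit of the state, the field $n$, taken modulo constants, therefore has a law proportional to the first two products in \eqref{eq:density}. The other two are constant along the orbit.

\subsection{Taylor expansion of the local weights}

Fix an orbit and a column $b$ at distance more than $60$ from $\cF_0$. Then $F_b$ is a function of the vector $y$ of gradients of $n$ in the square of radius $60$ around $b$. This vector ranges over a fixed lattice, and $|y|$ denotes its Euclidean norm. Let $F_b^{\rm in}$ be the sum of $U_c-\sum_{x\in c}e_x$ over the $41$ cells of $b$ centred at the cell containing the height $\hat H_b$.

For $\varrho>0$, call $y$ \emph{regular} if there is an affine function $\alpha_y$ such that
\begin{equation}\label{eq:regular}
\begin{aligned}
F_b(y')&\ge\alpha_y(y')-\varrho|y'-y|^2&&\text{for all }y',\\
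F_b^{\rm in}(y')&\le\alpha_y(y')+\varrho(1+|y'-y|^2)&&\text{if }|y'-y|\le\xi,\\
F_b(y)&\le F_b^{\rm in}(y)+\varrho .
\end{aligned}
\end{equation}

\begin{claim}\label{cl:taylor}
Let $\varrho=\xi^{-\kappa}$ with $\kappa$ small enough. If all columns within distance $300$ of $b$ are clean, then the value $y$ of the actual state is regular.
\end{claim}

\begin{proof}
Put $r=|y'-y|$, and keep the column $b$ fixed.

Suppose first that $r\le\xi$. Let $c$ be one of the $41$ cells; it is untainted by Lemma~\ref{lem:peierls}. Near $c$, the fields $\chi$ and $k-\sigma^*_c$ are the sums, over nine columns $b'$, of $KA(\one_{b'}\omega)$ and $B(\one_{b'}(\sigma^*-\sigma^*_c))$. The action translates each summand vertically. By Lemma~\ref{lem:regular}(2), each of the fields
\[
\chi,\qquad \phi-\sigma^*_c,\qquad \xi\nabla k,\qquad \xi^2\Delta k
\]
is $\lesssim\xi^{0.1}$ near $c$. Its change is $\lesssim\xi^{0.1}r/\ell$, and is linear in $y'-y$ up to an error $\lesssim\xi^{0.1}r^2/\ell^2$.

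View $U_c-\sum e_x$ as a function of these four fields, with the supremum norm. Its derivative is $\lesssim\xi^{1.1}$ and has Lipschitz constant $\lesssim\xi$. Since $\xi^{1.2}\ell^{-2}=\xi^{-0.6}$, there is a vector $a$ with $|a|\lesssim\xi^{0.3}$ and
\[
\big|F_b^{\rm in}(y')-F_b^{\rm in}(y)-a\cdot(y'-y)\big|\lesssim\xi^{-0.6}r^2 .
\]

The $41$ cells contain the core. Before the translation, $\sigma^*$ is constant within distance $R$ of every other cell of $b$: such a cell is either outside $J$, or covered by Lemma~\ref{lem:regular}(1). These cells therefore remain flat, and have $U_c\ge0$. As $s_b\le C$, we get $F_b(y')\ge F_b^{\rm in}(y')-C\xi^{-\kappa}$. At $y$ itself, Lemma~\ref{lem:regular} gives $F_b(y)\le F_b^{\rm in}(y)+C\xi^{-0.03}$. So \eqref{eq:regular} holds for $r\le\xi$, with
\[
\alpha_y(y')=F_b^{\rm in}(y)+a\cdot(y'-y)-\varrho .
\]

Now let $r>\xi$. Before the translation, $\sigma^*$ agrees on the columns near $b$ with one common staircase, except on boundedly many cells, where the difference is at most $C\xi^{0.05}$. After the translation we thus have $s_b\le C(1+r/R)$ and $\osc_c\sigma^*\le C(\xi^{0.05}+r/L)$. At most $\min(N,s_b)$ cells of $b$ are not flat. Lemma~\ref{lem:U} gives $F_b(y')\ge-\beta^C\xi^{-0.9}r^2$. On the other hand, $\alpha_y(y')\lesssim\xi^{1.2}+\xi^{0.3}r\lesssim\xi^{-0.7}r^2$. The first line of \eqref{eq:regular} follows.
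\end{proof}

\subsection{The Gaussian mixture}

Let $\theta'=10^{-6}\theta$, and let $\pi(v)\propto e^{-\theta'|v|^2}$ be a probability distribution on the lattice of gradients. Given a small $\varepsilon'>0$, choose $r_*$ such that $\pi(|v|>r_*)\le\varepsilon'$. These choices do not depend on $\beta$.

For each lattice point $v$ within distance $r_*$ of a regular point, choose such a regular point $v^\sharp$ and put
\[
G_v(y)=\pi(y-v)\exp\big(\alpha_{v^\sharp}(y)-\varrho|y-v^\sharp|^2\big).
\]
Put $G_v=0$ for all other $v$, and also whenever $b$ is within distance $60$ of $\cF_0$. The first line of \eqref{eq:regular} gives $\sum_vG_v\le e^{F_b}$ everywhere. If $y$ is regular and $|v-y|\le r_*$, then $v^\sharp$ exists and $|v^\sharp-y|\le2r_*$. The second line of \eqref{eq:regular} at $v^\sharp$ and the third line at $y$ then give, for large $\beta$,
\begin{equation}\label{eq:almost}
\sum_vG_v(y)\ge(1-\varepsilon')e^{-2\varrho(1+4r_*^2)}e^{F_b(y)}\ge(1-2\varepsilon')e^{F_b(y)} .
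\end{equation}

Given the state, make the following independent choices. Each column $b$ selects $v$ with probability $G_v(y)e^{-F_b(y)}$, and \emph{fails} with the remaining probability. Each pair $(b,Z)$ is selected with probability $1-e^{-\Psi_{b,Z}}$. Let $\cF$ consist of the columns within distance $100$ of a failed column or of a selected set $Z$. It contains $\cF_0$. Let $\cH$ be generated by the orbit, these choices, and the gradients of $\hat H$ on the edges inside $\cF$.

Given $\cH$, the factors in \eqref{eq:density} are modified as follows. A column that selected $v$ contributes $G_v$, and a pair that was not selected contributes $1$. Failed columns and selected pairs contribute functions of frozen gradients, which are constants. Each $G_v$ is a product of Gaussian functions of single gradients, and each edge that is not frozen appears in at least one and at most $121^2$ of the $G_v$. So the conditional law has the required form, with $g_e\le\theta$.

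It remains to check that $\cF$ is sparse. By Claim~\ref{cl:taylor}, it lies within distance $400$ of the union of three sets:
\begin{itemize}
\item the columns that are not clean, which are $2\xi^{-\kappa}$-sparse by \eqref{eq:peierls};
\item the columns that fail at a regular point, which are $2\varepsilon'$-sparse by \eqref{eq:almost};
\item the union of the selected sets $Z$.
\end{itemize}
By \eqref{eq:cover}, for large $\beta$ the third set contains a given $S$ with probability at most
\[
(\varepsilon')^{|S|}\,\tilde\E\exp\Big(\sum_bs_be^{-\dist(b,S)}\Big)\le(C\varepsilon')^{|S|}.
\]
For the last inequality, use $s_b\le C+t_b$, expand $e^{at_b}=1+\sum_{j\ge1}(e^{aj}-e^{a(j-1)})\one_{\{t_b\ge j\}}$, and apply \eqref{eq:peierls}. Hence $\cF$ is $C(\varepsilon')^\kappa$-sparse. Choosing $\varepsilon'$ small proves Theorem~\ref{thm:reduction}(1).

\subsection{Comparison with the microscopic height}

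Let $x$ lie in the square $b$. With probability tending to $1$ as $\beta\to\infty$, the column $b$ is clean. In that case there is $t_0\equiv\hat H_b\pmod L$ such that $\sigma^*(x,t)$ equals $\lambda(t)=\lceil(t-t_0)/L\rceil$ outside the core. On the vertical line through $x$ we write
\[
h-\lambda=(h-\phi)+(\phi-\sigma)+(\sigma-\lambda).
\]
Let $I$ be one of the intervals $(t_0,t_0+r]$ and $(t_0-r,t_0]$, with $r\le L$. We show that, with probability tending to $1$ uniformly in $L$, each of the three terms has a sum over $I$ of absolute value at most $(r+\xi^5)/10$, simultaneously for all such $I$.

For the first term, condition on everything except $h$. By \eqref{eq:joint},
\[
\E\big[e^{\ip f{h-\phi}}\,\big|\,Y\big]=\exp\Big(\frac\beta2\ip f{\Gamma f}+V(\phi)-V(\phi+\beta\Gamma f)\Big).
\]
For $f=\pm\xi^{-2}\one_{\{x\}\times I}$, Lemma~\ref{lem:mayer} and $\|\Gamma\delta_0\|_1\le3\ell^2$ bound this by $\exp(\xi^{-2.1}r)$. Chernoff's bound is summable over $r$, with a small sum.

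For the second term, $|\phi-\sigma|\le\xi^2(1+X_c)$ on every cell $c$. On cells outside the core with $X_c=0$ we have $|\phi-\sigma|\le\xi^{-0.4}$, by Lemma~\ref{lem:regular}(1). By Lemma~\ref{lem:anchored} and a union bound, with high probability $\sum_{|i|\le j}X_{b,i}\le\xi^{-3}j$ for all $j\ge1$. This gives the required bound.

For the third term, the core contributes at most $CR\xi^{0.05}$ to the sum of $|\sigma^*-\lambda|$. Given the sheet and the offsets, the trivial polymers are stochastically dominated by independent polymers, present with probabilities $w(\gamma)$. For that independent family, consider the sum of $\sum_\gamma|\sigma^\gamma|$ over the cells of $b$ within distance $j$ of the cell at height $\hat H_b$. By \eqref{eq:KP}, its mean and variance are at most $\xi^{-\kappa}j$. Chebyshev's inequality along dyadic $j$ shows that, with high probability, it is at most $j/50$ for all $j\ge1$. This again suffices.

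Since $h-\lambda$ is periodic and $L\ge10\xi^5$, we conclude that $|\sum_I(h-\lambda)|\le0.33r+0.3\xi^5$ for every $r\ge1$. The partial sums of $\lambda-\frac12$ at $t_0\pm r$ exceed their value at $t_0$ by at least $r/2$. Hence $|H_x-t_0|\le2\xi^5$, which proves Theorem~\ref{thm:reduction}(2).

\section{Delocalization with frozen edges}\label{sec:multi}

In this section we prove Theorem~\ref{thm:planar}. Sites of $(\Z/N\Z)^2$ are now denoted by $x,y$, and $S^{(r)}$ is the $r$-neighbourhood of a set $S$.

\subsection{Scales and spin waves}

Let $r_0=1$, let $r_1$ be large in terms of $\delta$, and let $r_{k+1}=r_k^{3/2}$ for $k\ge1$. The constant $\varepsilon$ will be small in terms of $r_1$. Random sets $\cC_1,\cC_2,\dots$ will be constructed below. Put $\cB_0=\cF$ and
\begin{gather*}
\cB_{k+1}=\cC_{k+1}\cup\{x\in\cB_k:\ 100r_k<\dist(x,y)\le10r_{k+1}\text{ for some }y\in\cB_k\},\\
\cF^k=\cB_k^{(2r_k)}\cup\bigcup_{j<k}\cB_j^{(200r_j)}.
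\end{gather*}
At stage $k$, the frozen edges are those with both endpoints in $\cF^k$. A site is \emph{free} at stage $k$ if its distance to $\cB_k$ exceeds $4r_k$.

We insert a real-valued midpoint into each edge, and give both halves the conductance $2g_e$ and the shift $a_e/2$. Integrating out the midpoints recovers the original weight. Freezing an edge means freezing both halves. Let $\mathsf D$ be the Dirichlet form of the subdivided graph.

\begin{claim}\label{cl:wave}
If $x$ is free at stage $k$, there is a function $w_x$ that is constant across frozen edges, vanishes at the sites at distance more than $r_k/4$ from $x$, and satisfies
\[
w_x(x)=1,\qquad \mathsf D(w_x)\le C\theta/(1+\ln r_k).
\]
If $\dist(x,y)\ge r_k$, then $w_x$ and $w_y$ are orthogonal for $\mathsf D$.
\end{claim}

\begin{proof}
For $k=0$ take the indicator function of $x$ in the subdivided graph.

We show by induction that a path which avoids $\cB_k^{(2r_k)}$, and whose endpoints are at distance $s$, has at least $\alpha_ks-1000r_{k-1}$ edges that are not frozen at stage $k$. Here $r_{-1}=0$, $\alpha_0=1$ and $\alpha_{k+1}=\alpha_k-100r_k/r_{k+1}$, so that $\alpha_k\ge\frac12$. The case $k=0$ is clear.

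Consider such a path at stage $k+1$. The points of $\cB_k$ within distance $200r_k$ of it are not in $\cB_{k+1}$. Their $200r_k$-neighbourhoods therefore form islands of diameter at most $500r_k$, at mutual distance at least $9r_{k+1}$. Successively delete from the path the stretch between its first and last visit to an island. If $j$ stretches are deleted, the $j+1$ remaining pieces have a total displacement $s'$ with
\[
s'\ge s-502r_kj,\qquad s'\ge8r_{k+1}(j-1).
\]
By induction they contain at least $\alpha_ks'-(j+1)r_k\ge\alpha_{k+1}s-1000r_k$ edges that are not frozen.

Now let $k\ge1$, and let $d$ be the graph distance in which frozen edges have length $0$. For free $x$ we have shown that $d(x,y)\ge\frac12\min(\dist(x,y),r_k)-Cr_k^{2/3}$. Let $w_x$ be the function of $d(x,\cdot)$ that equals $1$ up to $r_k^{3/4}$, equals $0$ beyond $r_k/10$, and is affine in $\ln d$ in between. Extend it linearly to the midpoints. Then $\mathsf D(w_x)\le C\theta(\ln r_k)^{-2}\sum_{j\le r_k}j^{-1}$, as required.
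\end{proof}

\subsection{Removing the integer constraints}

We construct increasing $\sigma$-fields $\cH_k$ and real fields $\psi^k$. At stage $k$ there is an $\cH_k$-measurable set of \emph{marked} sites, at mutual distance at least $r_k$. Given $\cH_k$, the field $\psi^k$ has the original Gaussian weight, with its frozen gradients prescribed and its differences between marked sites restricted to $\Z$. At stage $0$ all sites are marked, $\psi^0$ extends $n$, and we add the gradients inside $\cF^0$ to $\cH$.

To pass to stage $k+1$, declare all marked sites that are not free to be \emph{roots}. Then go through the free marked sites, beginning with $b$ and $b'$ if they are among them. Make each of them a root if it is at distance at least $r_{k+1}$ from all previous roots. Every remaining marked site $x$ is free, and has a root $x'$ within distance $r_{k+1}$.

Write
\[
\psi^k=\psi'+\sum_xs_xw_x,
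\]
where the sum is over these remaining sites and $\psi'$ is $\mathsf D$-orthogonal to all the $w_x$. The Gaussian weight factorizes, and $s_x$ has variance parameter $v_x=1/\mathsf D(w_x)$. The shifts $a_e$ affect only the centre of $s_x$.

Since $w_x$ vanishes at the other marked sites, the only constraint on $s_x$ is $s_x+\psi'_x-\psi'_{x'}\in\Z$. Summing over $s_x$ leaves a factor $\Theta_x(\psi'_x-\psi'_{x'})$, where $\Theta_x$ is a periodized Gaussian density of variance $v_x$. By Poisson summation and Claim~\ref{cl:wave}, if $\varepsilon$ is small enough, then
\[
|\Theta_x-1|\le3e^{-2\pi^2v_x}\le\eta_k:=\tfrac1{10}r_{k+2}^{-100}.
\]

Write $\Theta_x=(1-\eta_k)+(\Theta_x-1+\eta_k)$. Independently for each $x$, select one of the two terms with probability proportional to its value. Let $\cC_{k+1}$ be the set of sites where the second term is selected. Given $\cH_k$, this set is $3\eta_k$-sparse. Define $\psi^{k+1}$ by replacing the $s_x$ with independent \emph{real} Gaussian variables that have the same centres and variances. This does not change the values at the roots.

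Given $\cH_k$ and $\cC_{k+1}$, the field $\psi^{k+1}$ has the Gaussian weight, with integer constraints only between the roots, multiplied by $\prod_{x\in\cC_{k+1}}(\Theta_x-1+\eta_k)$. Each factor of this product depends only on the gradients of $\psi^{k+1}$ within distance $2r_{k+1}$ of $x$. We now reveal all gradients inside $\cF^{k+1}$, which defines $\cH_{k+1}$ and makes these factors constant. Among roots joined by frozen edges we keep only one, as the other constraints are redundant. The remaining roots are the new marked sites.

They are at mutual distance at least $r_{k+1}$. Indeed, two roots that are closer are both not free, so they are within distance $4r_k$ of points $y,y'\in\cB_k$. If $\dist(y,y')\le100r_k$, both roots lie in the frozen ball of radius $200r_k$ around $y$. Otherwise $y\in\cB_{k+1}$, and both lie in the frozen ball of radius $2r_{k+1}$ around $y$. This completes the construction.

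\subsection{Conclusion of the argument}

Put $q_k=r_{k+1}^{-100}$. If $x_1,\dots,x_j$ are at mutual distance more than $100r_k$, then
\[
\Pp(x_1,\dots,x_j\in\cB_k)\le q_k^j .
\]
For $k=0$ this holds if $\varepsilon\le q_0$. For the induction step, each $x_i\in\cB_{k+1}$ either belongs to $\cC_{k+1}$, or belongs to $\cB_k$ together with a partner $y_i$. All these points of $\cB_k$ are more than $100r_k$ apart. The probability is therefore at most $(3\eta_k+Cr_{k+1}^2q_k^2)^j\le q_{k+1}^j$.

Let $m$ be defined by $r_m\le\dist(b,b')<r_{m+1}$; for small $\varepsilon$ we have $m\ge1$. Consider the $\cH_m$-measurable event that $b$ and $b'$ are at distance more than $10r_{k+1}$ from $\cB_k$ for all $k\le m$. It fails with probability at most $C\sum_kr_{k+1}^2q_k\le\delta$.

On this event, $b$ and $b'$ are roots at every step. By Claim~\ref{cl:wave}, frozen edges never join them to another root, so they remain marked. Hence $n_b-n_{b'}=\psi^m_b-\psi^m_{b'}$. Condition on $\cH_m$ and on the component of $\psi^m$ orthogonal to $w_b$. The difference then has a discrete Gaussian law on $\Z$ with variance parameter
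\[
v\ge\kappa\theta^{-1}\ln\dist(b,b').
\]
This law is unimodal and its atoms are at most $C/\sqrt v$. Each residue class modulo $L$ thus has probability at most $C/\sqrt v+C/L$. This proves Theorem~\ref{thm:planar}.

\section{Proof of the result for the gauge theory}\label{sec:end}

Let $\delta\in(0,1)$, and let $\varepsilon$ be given by Theorem~\ref{thm:planar} for $\delta/8$. Let $\theta\le\varepsilon$, and apply Theorem~\ref{thm:reduction} with $\theta$, $\varepsilon$ and $\delta/8$. Put $d=\dist(x,y)$ and $t=(\delta^{-1}\ln d)^{1/2}+4\xi^5$. The squares $b$ and $b'$ containing $x$ and $y$ satisfy $\dist(b,b')\ge d/R-1$, and $L\ge d$. Therefore
\begin{align*}
\Pp\big(|H_x-H_y|_L^2<\delta^{-1}\ln d\big)&\le\frac\delta4+2\tilde\Pp\big(|\hat H_b-\hat H_{b'}|_L\le t\big)\\
&\le\frac\delta2+Ct\Big(\sqrt{\frac\theta{\ln(d/R-1)}}+\frac1d\Big).
\end{align*}
At fixed $\beta$, the last term tends to $C\sqrt{\theta/\delta}$ as $d\to\infty$. We choose $\theta$ so that this limit is less than $\delta/2$, then $\beta_0$, and finally $d_0$. This proves Theorem~\ref{thm:main}.

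\appendix

\section{Mayer expansion}\label{app:mayer}

We use the following tree-graph inequality \cite{PY17,U17}. Suppose that $u_{ij}\in\R$ and $b_i\ge0$ satisfy $\sum_{i<j\in I}u_{ij}\ge-\sum_{i\in I}b_i$ for all $I\subset\{1,\dots,n\}$. Then
\begin{equation}\label{eq:tree}
\Big|\sum_{\text{connected graphs}}\ \prod_{ij}(e^{-u_{ij}}-1)\Big|\le e^{\sum_ib_i}\sum_{\text{trees}}\ \prod_{ij}(1-e^{-|u_{ij}|}),
\end{equation}
where the graphs have vertex set $\{1,\dots,n\}$. By taking limits, one may allow $u_{ij}=+\infty$.

\begin{proof}[Proof of Lemma~\ref{lem:mayer}]
A \emph{molecule} is a nonzero integer function whose support is connected by steps of length at most $\beta^3$. Then $e^{-V}$ is the partition function of a gas of molecules with activities $e^{-2\pi^2\beta\ip q{\Gamma q}+2\pi i\ip q\phi}$. The pair interaction is $+\infty$ if the supports are within distance $\beta^3$, and $4\pi^2\beta\ip q{\Gamma q'}$ otherwise.

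Let $G_1=(\Delta+\beta^{-2})^{-1}$. We have $\Gamma\ge G_1$ and $\sum_{|x|>\beta^3}G_1(x)\le e^{-\kappa\beta^2}$. So the hypothesis of \eqref{eq:tree} holds with
\[
b(q)=2\pi^2\beta\ip q{(\Gamma-G_1)q}+\|q\|_2^2 .
\]
The modulus of the activity, multiplied by $e^{b(q)}$, is $a(q)=\exp(-2\pi^2\beta\ip q{G_1q}+\|q\|_2^2)$. Since $G_1(0)=G(0)+O(1/\beta)$, unit charges have $a(q)\le Cz_0$.

All other molecules satisfy
\[
\ip q{G_1q}\ge0.3+\|q\|_2^2/200 .
\]
For $\|q\|_2^2\ge4$ this follows from $G_1\ge1/12.01$. The remaining molecules consist of two or three unit charges. The maximum principle gives $0\le G_1(x)\le G(0)-\frac16+o(1)$ for $x\ne0$. Their energies are therefore at least $\frac13-o(1)$ and $\frac23-G(0)-o(1)$, respectively.

At most $\beta^{Cn}$ molecules with $\|q\|_2^2=n$ contain a given site. Hence the sum of $a(q)e^{5\|q\|_1}$ over the molecules containing a given site is at most $Cz_0$, and it is at most $z_0^{1.15}$ if unit charges are excluded.

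Each tree factor in \eqref{eq:tree} is at most $\sum_{x,y}|q_x||q'_y|\,\mu(x-y)$, where $\mu(x)=4\pi^2\beta\Gamma(x)+\one_{\{|x|\le\beta^3\}}$. This kernel satisfies $\sum_x\mu(x)e^{3|x|\xi^{-0.95}}\le C\beta\ell^2$. Summing over trees with prescribed degrees, we see that the Mayer series converges geometrically, with ratio $C\beta\ell^2z_0\lesssim\xi^{-0.2}$. Also $\Gamma(0)=G(0)+O(1/\ell)$. Collecting terms with the same total charge distribution $q$, we obtain
\[
-V(\phi)=2z_0\sum_x\cos2\pi\phi_x+\sum_qv(q)\cos2\pi\ip q\phi ,
\]
with real coefficients that are invariant under the lattice symmetries and satisfy
\[
\sum_q|q_x|\,|v(q)|\exp\big(\|q\|_1+\xi^{-0.95}t(q)\big)\lesssim\xi^{-2.2}.
\]
Here $t(q)$ is the least size of a connected set containing the support of $q$.

For $q\ne0$ with $t(q)\le\xi$, put
\[
P^q=|v(q)|\,\|q\|_1\sum_y|q_y|(1-\cos2\pi\phi_y)-v(q)\big(1-\cos2\pi\ip q\phi\big).
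\]
This is nonnegative, by the subadditivity of $|\sin|$ and the Cauchy--Schwarz inequality. Summing over these $q$, define
\[
P_x=\sum_q\frac{|q_x|}{\|q\|_1}P^q,\qquad 2z=2z_0+\sum_q|v(q)|\,\|q\|_1|q_0| .
\]
Assertion (1) holds with $\rho(x-y)=C\sum_q|v(q)||q_x||q_y|$. For $t(q)>\xi$, divide $|v(q)|+v(q)\cos2\pi\ip q\phi$ equally among the connected sets $T$ of size $t(q)$ that contain the support of $q$. This defines $P_T$ and gives (2).
\end{proof}

\section{Energy of a kink}\label{app:kink}

\begin{proof}[Proof of Lemma~\ref{lem:kink}]
(1) For every integer $n$ we have $|\sigma_{c'}-n|\le3|\bar\phi_{c'}-n|+3(|\bar\phi_{c'}-\sigma_{c'}|-0.6)_+$. Hence
\begin{equation}\label{eq:Dn}
D_c\lesssim\sum_{x\in c^+}(\phi_x-n)^2+\xi^3\sum_{\dist(c,c')\le2}(|\bar\phi_{c'}-\sigma_{c'}|-0.6)_+^2 .
\end{equation}
Take $n$ nearest to the mean of $\phi$ over $c^+$. By the Poincaré inequality, the first sum is $\lesssim\sum_{c^+}(\dist(\phi_x,\Z)^2+\xi^2|\nabla\phi_x|^2)$. Summing over $c$ proves (1).

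(2) Fix a vertical line $x$, and let $f$ be the linear interpolation of $\phi(x,\cdot)$. Let $I_x$ be the integral over one period of
\[
e(t)=\frac1{2\beta}f'(t)^2+4z\sin^2\pi f(t).
\]
The vertical gradient terms and the potential terms of $\cE$ on this line add up to at least $(1-C/\xi)I_x$. We use the classical Bogomolny--Modica--Mortola bound $e\ge\tau|w'|$, where $w(t)=\frac\pi2\int_0^{f(t)}|\sin\pi u|\,du$. As $w$ increases by $1$ over a period, $I_x\ge\tau$.

Choose $t_x$ with $f(t_x)=\frac12$. Let $I(r)$ be the integral of $e$ over the part of the circle at distance more than $r$ from $t_x$. We claim that
\begin{equation}\label{eq:offkink}
I(R/2)\le C(I_x-\tau)+\xi^{-10}.
\end{equation}
This is clear if $I_x\ge1.1\tau$. Otherwise $w$ decreases by at most $0.05$ in total over a period. So $w(t_x+r)\ge0.45$ and $w(t_x-r)\le0.55$ for $0\le r\le L/2$. When $0\le w\le1$ we have $\sin^2\pi f=4w(1-w)$. Since $\tau\le C\xi z$, it follows that
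\[
I(r)\le I_x-\tau+\tau\big(1-w(t_x+r)\big)_++\tau\,w(t_x-r)_+\le I_x-\tau-C\xi I'(r).
\]
Gronwall's inequality gives $I(r)\le I_x-\tau+\tau e^{-r/C\xi}$, which proves \eqref{eq:offkink}.

Call a cell exceptional if, for more than half of the lines in its column, $t_x$ is within distance $4R$ of the height of its centre. The exceptional cells of a column lie among $9$ consecutive cells.

Let $c$ be another cell. By the Poincaré inequality on horizontal slices of $c^+$, the squared $\ell^2$ distance from $\phi$ to its slice averages is $\lesssim\xi^2$ times the horizontal gradient energy in $c^+$. Among the lines of the column whose point $t_x$ is far from $c$, choose one on which two quantities are at most a constant times their averages over those lines: the squared distance to the slice averages, and the integral of $e$ over the heights of $c^+$. On this line, the one-dimensional Poincaré inequality bounds the squared distance from $\phi$ to some integer $n$ by $\beta^C\xi^2$ times that integral.

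Thus $\sum_{c^+}(\phi-n)^2$ is $\lesssim\xi^2$ times the sum of the horizontal gradient energy in $c^+$ and the contributions of $c^+$ to the quantities $I(R/2)$. Insert this into \eqref{eq:Dn}, sum over $c$, and use \eqref{eq:offkink}. The total error $\xi^{-10}L^2$ is absorbed by $C\tau L^2/\xi$. This proves (2).

(3) Let $m^2=8\pi^2\beta z$. Put $f(t)=\frac2\pi\arctan e^{mt}$ for $|t|\le R$. Continue $f$ by $0$ on $[-L/2,-R)$, by $1$ on $(R,L/2]$, and then with period $(0,0,1)$. Writing $\E_0$ for the expectation in the sector $s=0$, Jensen's inequality gives
\[
\ln(Z_1/Z_0)\ge-\E_0[S(Y+f)-S(Y)].
\]
This sector is symmetric under $Y\mapsto-Y$. So the term linear in $Y$ has mean zero, and
\[
\E_0[\cos2\pi\phi_x-\cos2\pi(\phi_x+a)]\le1-\cos2\pi a .
\]
The function $Kf$ is an integer outside a slab of thickness $3R$, and $|Kf-f|=|\Gamma\Delta f|\lesssim\xi^{-0.2}$. The terms $P_x$ and $P_T$ therefore contribute $\lesssim\xi^{0.82}N^2$. The continuum kink has energy exactly $\tau$, so the remaining terms contribute at most $\tau L^2+\beta^C\xi^{0.8}N^2$.
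\end{proof}

\begin{thebibliography}{LMW81}
\small
\bibitem[ABS24]{ABS24} O.~Aharony, N.~Barel and T.~Sheaffer. Effective strings in QED$_3$. Preprint, 2024.
\bibitem[B78]{B78} D.~C. Brydges. A rigorous approach to Debye screening in dilute classical Coulomb systems. \emph{Comm. Math. Phys.} 58 (1978).
\bibitem[B84]{B84} C.~Borgs. Translation symmetry breaking in four dimensional lattice gauge theories. \emph{Comm. Math. Phys.} 96 (1984).
\bibitem[BPR24]{BPR24} R.~Bauerschmidt, J.~Park and P.-F. Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52 (2024).
\bibitem[CPV16]{CPV16} M.~Caselle, M.~Panero and D.~Vadacchino. Width of the flux tube in compact U(1) gauge theory in three dimensions. \emph{JHEP} 02 (2016), 180.
\bibitem[D72]{D72} R.~L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).
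\bibitem[DEG26]{DEG26} P.~Dario, D.~van Engelenburg and C.~Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743.
\bibitem[FILS78]{FILS78} J.~Fröhlich, R.~Israel, E.~H. Lieb and B.~Simon. Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62 (1978).
\bibitem[FS81]{FS81} J.~Fröhlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).
\bibitem[G01]{G01} P.~Gács. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103 (2001).
\bibitem[GJS76]{GJS76} J.~Glimm, A.~Jaffe and T.~Spencer. A convergent expansion about mean field theory. \emph{Ann. Phys.} 101 (1976).
\bibitem[GM82]{GM82} M.~Göpfert and G.~Mack. Proof of confinement of static quarks in 3-dimensional U(1) lattice gauge theory for all values of the coupling constant. \emph{Comm. Math. Phys.} 82 (1982), 545--606.
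\bibitem[GS24]{GS24} C.~Garban and A.~Sepúlveda. Statistical reconstruction of the GFF and KT transition. \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem[HHH81]{HHH81} A.~Hasenfratz, E.~Hasenfratz and P.~Hasenfratz. Generalized roughening transition and its effect on the string tension. \emph{Nucl. Phys. B} 180 (1981), 353--367.
\bibitem[IPZ80]{IPZ80} C.~Itzykson, M.~E. Peskin and J.-B. Zuber. Roughening of Wilson's surface. \emph{Phys. Lett. B} 95 (1980).
\bibitem[JL26]{JL26} J.~Jiang and S.~Lang. No roughening transition for the Ising model on $\Z^d$ with $d\ge4$. arXiv:2611.27805.
\bibitem[KP86]{KP86} R.~Kotecký and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103 (1986).
\bibitem[L22]{L22} P.~Lammers. Height function delocalisation on cubic planar graphs. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem[L81]{L81} M.~Lüscher. Symmetry-breaking aspects of the roughening transition in gauge theories. \emph{Nucl. Phys. B} 180 (1981), 317.
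\bibitem[LL26]{LL26} B.~Laslier and E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem[LMW81]{LMW81} M.~Lüscher, G.~Münster and P.~Weisz. How thick are chromo-electric flux tubes? \emph{Nucl. Phys. B} 180 (1981), 1.
\bibitem[M91]{M91} B.~Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem[MW81]{MW81} G.~Münster and P.~Weisz. On the roughening transition in abelian lattice gauge theories. \emph{Nucl. Phys. B} 180 (1981), 13.
\bibitem[OS25]{OS25} S.~Ott and F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.
\bibitem[P77]{P77} A.~M. Polyakov. Quark confinement and topology of gauge theories. \emph{Nucl. Phys. B} 120 (1977).
\bibitem[PY17]{PY17} A.~Procacci and S.~Yuhjtman. Convergence of Mayer and virial expansions and the Penrose tree-graph identity. \emph{Lett. Math. Phys.} 107 (2017), 31.
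\bibitem[S67]{S67} Z.~Šidák. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62 (1967).
\bibitem[T26]{T26} T.~S. Tomar. Area law for three-dimensional U(1) lattice gauge theory with the Wilson action at every coupling. arXiv:2611.38488.
\bibitem[U17]{U17} D.~Ueltschi. An improved tree-graph bound. arXiv:1705.05353.
\end{thebibliography}

\end{document}
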